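\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\ep{\varepsilon}
\def\F{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\W{\overline{W}}
\def\M{t_{\mathrm{meet}}}
\def\RM{\tau_{\mathrm{meet}}}
\def\rel{t_{\mathrm{rel}}}
\def\dd{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Gaussian fluctuations for CRW]{Gaussian Fluctuations for Coalescing Random Walks on General Markov Chains}
\author{Claude}
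\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider coalescing random walks driven by an arbitrary non-explosive Markov chain and started from an arbitrary set. We prove that the number of particles in a finite set is within Kolmogorov distance $C/\sigma$ of a Gaussian, where $\sigma$ is its standard deviation and $C$ is an absolute constant. Thus the fluctuations are asymptotically Gaussian if and only if the variance diverges. One ingredient is a Lee--Yang theorem: the generating polynomial of the occupied set does not vanish when all variables have real part larger than $1/2$.

In the mean field Big Bang regime we determine the variance for every finite set, as well as the joint Gaussian fluctuations in space and time. The ratio of variance to mean is given by an explicit formula with values in $[1/3,1]$. This applies to all infinite transitive graphs of at least quadratic growth, including $\ZZ^d$ for $d\ge2$, to finite transitive chains at times between the relaxation time and the meeting time, and to bounded degree expanders after the mixing time. These results answer both parts of a question of Hermon, Li, Yao and Zhang.
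\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be finite or countable, and let $\mathbf r=\{r_{x,y}\}$ be the jump rates of a non-explosive Markov chain on $V$ with transition probabilities $p_t$. The system of \emph{coalescing random walks} (\textbf{CRW}) starts with a particle at each site of a deterministic set $\xi_0\subset V$. Each ordered pair $(x,y)$ carries an independent Poisson clock of rate $r_{x,y}$, and at each ring whatever sits at $x$ moves to $y$. Let $\xi_t$ be the occupied set at time $t$, and write
\[
\xi_t(x)=\1[x\in\xi_t],\qquad \xi_t(f)=\sum_{x\in\xi_t}f(x),\qquad P_t(x)=\E\xi_t(x).
\]

Much of the theory concerns the mean $P_t$ when $\xi_0=V$. Bramson and Griffeath \cite{BG} found its asymptotics on $\ZZ^d$. Hermon, Li, Yao and Zhang \cite{HLYZ} proved the mean field law for large classes of transitive and random graphs in the \emph{Big Bang regime}, the period in which many particles remain. An inequality of Arratia \cite{Arratia} gives $\Var|\xi_t\cap A|\le\E|\xi_t\cap A|$ for finite $A$. The last problem of \cite[Section 1.4]{HLYZ} asks for more:
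\begin{itemize}
\item[(i)] Does $|\xi_t\cap A|$ satisfy a central limit theorem?
\item[(ii)] If it does, what is the variance?
\end{itemize}
We answer (i) for every chain, initial set, time and finite set $A$, with the optimal rate. We answer (ii) in the mean field regime.

\subsection{Statements of our results}

\subsubsection{General Markov chains}
The first two theorems assume no symmetry, reversibility, transience or bound on the rates. We write $\kappa_k$ for the $k$-th cumulant and $\Phi$ for the standard normal distribution function.

\begin{theorem}\label{t:clt}
There is an absolute constant $C$ with the following property. Take any $(V,\mathbf r)$, $\xi_0$, $t$ and finite $A\subset V$. Let $N=|\xi_t\cap A|$ and suppose that $\sigma^2=\Var N>0$. Then $|\kappa_k(N)|\le C^kk!\,\sigma^2$ for all $k\ge2$, and
\[
\sup_{y\in\mathbb R}\left|\P\left(\frac{N-\E N}{\sigma}\le y\right)-\Phi(y)\right|\le\frac C\sigma .
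\]
Along any sequence of such data, $(N-\E N)/\sigma$ is asymptotically standard normal if and only if $\sigma\to\infty$.
\end{theorem}

By duality, the same statement holds for the number of distinct opinions held by a finite set of voters at time $t$, in any voter model on a finite set whose initial opinions are all different.

\begin{theorem}[Lee--Yang theorem for CRW]\label{t:ly}
For any $(V,\mathbf r)$, $\xi_0$, $t$ and finite $A\subset V$,
\[
\E\prod_{x\in\xi_t\cap A}z_x\ne0\qquad\text{whenever }\re z_x>\tfrac12\text{ for all }x\in A .
\]
\end{theorem}

\subsubsection{The mean field regime}
For the remaining results the rates are symmetric and $\xi_0=V$. Let $\RM$ be the first meeting time of two independent walks, which start at $x$ and $y$ under $\P_{x,y}$. Norms and inner products refer to counting measure. We consider sequences indexed by $n$ and usually omit the index.

\begin{definition}\label{d:mf}
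A sequence of symmetric chains and times $t=t_n$ is in the \emph{mean field regime with density $\rho=\rho_n$} if, for every fixed $u>0$,
\begin{align}
&\sup_x\Big|\rho\sum_y\P_{x,y}(\RM\le ut)-2u\Big|\to0,\tag{M1}\label{M1}\\
&\sup_xp_{ut}(x,x)=o(\rho),\tag{M2}\label{M2}\\
&\sup_xP_{ut}(x)=O(\rho).\tag{M3}\label{M3}
\end{align}
\end{definition}

Condition \eqref{M1} says that a walk meets new walks at a constant rate. It forces $\rho\to0$, since the sum is at least $1$. Condition \eqref{M2} says that a walk spreads over a region containing many particles, and \eqref{M3} is a rough a priori bound.

\begin{theorem}\label{t:field}
In the mean field regime the following hold for fixed $0<u\le v$ and any sequence $\ell=\ell_n>0$.
\begin{enumerate}
\item[(a)] $\sup_x|P_{ut}(x)/\rho-1/u|\to0$.
\item[(b)] Uniformly over $f,g:V\to[-1,1]$ with $\|f\|_1,\|g\|_1\le\ell$,
\[
\frac{\Cov(\xi_{ut}(f),\xi_{vt}(g))}{\rho}
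=\frac u{v^2}\langle f,p_{(v-u)t}g\rangle-\frac2{u^2v^2}\int_0^us^2\langle f,p_{(u+v-2s)t}g\rangle\dd s+o(\ell).
\]
\item[(c)] Suppose $\rho\ell\to\infty$. Fix $u_1,\dots,u_k>0$, and let $f_1,\dots,f_k$ be finitely supported functions as in (b). If the covariance matrix of
\[
(\rho\ell)^{-1/2}\big(\xi_{u_jt}(f_j)-\E\xi_{u_jt}(f_j)\big)_{j\le k}
\]
converges, then this vector converges in law to the centered Gaussian vector with the limiting covariance.
\end{enumerate}
\end{theorem}

Taking $f=g=\1_A$ and $u=v=1$, and using Theorem \ref{t:clt}, we obtain the answer to (ii).

\begin{corollary}\label{c:var}
In the mean field regime, uniformly over finite nonempty $A$,
\begin{equation}\label{e:fano}
\frac{\Var|\xi_t\cap A|}{\E|\xi_t\cap A|}=1-\frac2{|A|}\sum_{x,y\in A}\int_0^1s^2\,p_{2(1-s)t}(x,y)\dd s+o(1).
\end{equation}
The main term lies in $[1/3,1]$. Hence $|\xi_t\cap A|$ is asymptotically Gaussian if and only if $\rho|A|\to\infty$, and the rate of convergence is $O((\rho|A|)^{-1/2})$.
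\end{corollary}

The ratio tends to $1$ when a walk started uniformly in $A$ is unlikely to be in $A$ at times of order $t$. It tends to $1/3$ when the walk is likely to be there, for instance when $A=V$ is finite.

\subsubsection{Transitive chains and the configuration model}
For a finite chain, let $\pi$ be the uniform law, $\M=\E_{\pi,\pi}\RM$, and $\rel$ the inverse spectral gap. Transitive chains are taken to be irreducible with total jump rate $1$, and for them we put $G(t)=\int_0^tp_s(o,o)\dd s$. Following \cite{HLYZ}, a sequence of finite transitive chains is \emph{uniformly transient} if
$\lim_{a\to\infty}\limsup_n\int_{a\wedge\rel}^{\rel}p_s(o,o)\dd s=0$.

\begin{theorem}\label{t:ex}
Each of the following is in the mean field regime.
\begin{enumerate}
\item[(a)] Simple random walk on a fixed infinite, connected, locally finite transitive graph whose balls of radius $R$ have at least $cR^2$ vertices, with $t\to\infty$ and $\rho=G(t)/t$.
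\item[(b)] Finite transitive chains with $\rel\ll t\ll\M$ and $\rho=2\M/(|V|t)$.
\item[(c)] Uniformly transient finite transitive chains with $1\ll t\ll\M$ and $\rho=G(t)/t$.
\item[(d)] Finite graphs with unit edge rates, bounded degrees and $\rel=O(1)$, with $\log|V|\ll t\ll|V|$ and $\rho=2\M/(|V|t)$.
\end{enumerate}
\end{theorem}

Part (a) requires neither transience nor unimodularity. Part (d) covers, with high probability, the configuration models with degrees in $[3,\bar d]$ studied in \cite{HLYZ}.

\begin{corollary}\label{c:zd}
On $\ZZ^d$ with $d\ge2$, define for $\varphi\in C_c^\infty(\mathbb R^d)$ and $u>0$
\[
\Xi^t_u(\varphi)=\big(G(t)\,t^{d/2-1}\big)^{-1/2}\sum_x\varphi(x/\sqrt t)\big(\xi_{ut}(x)-P_{ut}(x)\big).
\]
As $t\to\infty$, the finite-dimensional distributions of $\Xi^t$ converge to those of the mild solution, started from zero at $u=0$, of
\begin{equation}\label{e:spde}
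\partial_u\Xi=\frac1{2d}\Delta\Xi-\frac2u\,\Xi+\frac1u\,\dot B_0+\frac1{\sqrt{ud}}\sum_{i=1}^d\partial_i\dot B_i ,
\end{equation}
where $\dot B_0,\dots,\dot B_d$ are independent space-time white noises.
\end{corollary}

\subsection{Discussion of our results and related previous works}

\subsubsection{Earlier results on fluctuations}
For Kingman's coalescent, the central limit theorem and the ratio $1/3$ go back to Griffiths \cite{Griffiths}; see Limic and Talarczyk \cite{LT} for a functional version. On the line, Gaussian limits for coalescing Brownian motions are proved in \cite{GF,DG}, and Pfaffian methods are available for nearest-neighbor systems \cite{Sniady}. The one-dimensional arguments use the ordering of the particles.

On $\ZZ^d$ with $d\ge2$, Arratia \cite{Arratia} obtained a Poisson limit in windows containing a bounded number of particles. Correlations at fixed sites are studied in \cite{LTZ,Yu}. The correlations in \eqref{e:fano} live on the larger, diffusive scale. Limits of Ornstein--Uhlenbeck type are known for other reacting systems, such as weakly annihilating particles \cite{Dittrich} and coagulation-fragmentation in equilibrium \cite{RR}.

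Theorem \ref{t:clt} also applies to the number of urns occupied by independent balls with arbitrary laws: let each initial particle jump once, to an absorbing state. For identically distributed balls, see \cite{Englund,HJ}.

\subsubsection{A prediction from field theory}
Annihilating walks started from the Bernoulli$(1/2)$ product measure are, at a fixed time, an independent $1/2$-thinning of CRW started from $V$. Indeed, a cluster survives exactly when it contains an odd number of initial particles. So \eqref{e:fano} holds for them with $2/|A|$ replaced by $1/|A|$. On $\ZZ^d$ the resulting Fourier multiplier is $1-f_2(x)$, where $x=t|k|^2/(2d)$ and
\[
f_2(x)=\int_0^1s^2e^{-2x(1-s)}\dd s=\frac1{2x}-\frac1{2x^2}+\frac{1-e^{-2x}}{4x^3}.
\]
This is the scaling function that Lee \cite[Equation (62)]{Lee} found, non-rigorously, at leading order of a renormalization group expansion about $d=2$.

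\subsubsection{Zeros of polynomials}
Borcea, Br\"and\'en and Liggett \cite{BBL} showed that symmetric exclusion preserves a zero-free property, by reducing to an operation on two sites. Liggett and Vandenberg-Rodes \cite{LV} proved real-rootedness for Kingman's coalescent. We follow the strategy of \cite{BBL}, but with a different region, because real-rootedness fails for CRW. For example, if three particles each move to a common site with a small probability $q$, then $\P(N=2)^2\sim9q^4$ is smaller than $4\P(N=1)\P(N=3)\sim4q^3$.

Zero-free regions are a standard route to central limit theorems \cite{LPRS,MS}. A zero-free disc about $1$ gives the bound $O(\log|A|/\sigma)$, and Michelen and Sahasrabudhe \cite{MS} show that the logarithm is needed in general. Theorem \ref{t:clt} therefore requires a second idea.

\subsection{Ingredients of our proofs}
The second idea is that tilting by $e^{\theta N}$ changes the variance of $N$ only by a factor $1+O(\theta)$. Deleting a particle removes all dependence on its later jumps, and each particle has at most one partner in its next collision. These two facts make a certain operator an approximate isometry under the tilted law. This compares the tilted variance with the relative entropy and gives a closed differential inequality. The operator is modeled on the divergence of Malliavin calculus, and the use of entropy as the energy of a drift is in the spirit of F\"ollmer \cite{Follmer}.

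For Theorem \ref{t:field} we expand over short time steps, as van den Berg and Kesten \cite{BK} did for the mean. The main task is to replace the number of colliding pairs by a linear function of the configuration, with an error smaller than the fluctuations. Theorem \ref{t:ly} supplies the bounds on cumulants which make this possible, with no use of the geometry of the chain.

\subsection{Further problems}
\begin{open}
Does a local limit theorem hold in the generality of Theorem \ref{t:clt}?
\end{open}
\begin{open}
Our variance formula for the configuration model needs $t\gg\log|V|$. Does it hold for $A=V$ whenever $1\ll t\ll|V|$?
\end{open}

\subsection*{Organization of the remaining text}
Section \ref{s:prelim} contains preliminaries. Theorems \ref{t:ly}, \ref{t:clt} and \ref{t:field} are proved in Sections \ref{s:ly}, \ref{s:tilt} and \ref{s:mf} respectively. Section \ref{s:ex} treats the examples.

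\section{Preliminaries: finite schemes and negative dependence}\label{s:prelim}

\subsection{Finite schemes}\label{ss:scheme}
A \emph{finite scheme} consists of a finite set $V$, a subset $\xi_0$, and steps $(a_k,b_k,q_k)$ for $1\le k\le L$, with $a_k\ne b_k$ in $V$ and $0<q_k<1$. Let $\omega_k$ be independent Bernoulli$(q_k)$ variables. At step $k$, whatever sits at $a_k$ moves to $b_k$ if $\omega_k=1$, and nothing happens otherwise. This defines $\xi_1,\dots,\xi_L$.

Every CRW is a limit of finite schemes. If $V$ is finite, the generator of the positions of the initial particles is $\sum r_{a,b}(J_{ab}-I)$, where $J_{ab}$ moves everything at $a$ to $b$. Since $J_{ab}^2=J_{ab}$, each summand generates a step as above. The Lie--Trotter formula then gives joint convergence in law at finitely many times. If only $\xi_0$ is finite, suppress the jumps that leave a large finite set and use non-explosion. In general, exhaust $\xi_0$ by finite sets. The variables $\xi_t(x)$, and the variables $m(z)$ below, increase to their limits.

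\subsection{Negative dependence}
Write $\xi_t[B]=\1[B\subset\xi_t]$. Inequalities of the following kind are due to Arratia \cite{Arratia} and van den Berg and Kesten \cite{BK}.

\begin{lemma}\label{l:neg}
\textup{(a)} If $B,B'$ are finite and disjoint, then $\Cov(\xi_t[B],\xi_t[B'])\le0$.

\textup{(b)} Fix $s<t$, and let $m(z)$ be the number of sites of $\xi_s$ whose particle is at $z$ at time $t$. For $z\ne z'$, the events $\{m(z)\ge i\}$ and $\{m(z')\ge j\}$ are nonpositively correlated.
\end{lemma}

\begin{proof}
It suffices to treat a finite scheme. Reimer's inequality \cite{Reimer} states that, on a finite product space, the probability that two events are certified by disjoint sets of coordinates is at most the product of their probabilities. A trajectory is certified by those $\omega_k$ for which it is at $a_k$ at time $k-1$. Trajectories with different endpoints never meet, so their certificates are disjoint. Each event in the lemma is certified by trajectories ending in $B$, $B'$, $\{z\}$ or $\{z'\}$ respectively.
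\end{proof}

Part (a) gives, for summable $f$ and summable $K\ge0$,
\begin{gather}
\E\xi_t[B]\le\prod_{x\in B}P_t(x),\qquad \Var\xi_t(f)\le2\sum_xf(x)^2P_t(x),\label{e:neg1}\\
\Var\sum_BK(B)\xi_t[B]\le\sum_{B\cap B'\ne\emptyset}K(B)K(B')\prod_{x\in B\cup B'}P_t(x).\label{e:neg2}
\end{gather}
Expanding $\prod_x(1+(e^{h(x)}-1)\xi_t(x))$ and using \eqref{e:neg1}, we also get
\begin{equation}\label{e:neg3}
\log\E e^{\xi_t(h)}\le2\,\E\xi_t(h)\qquad\text{for }0\le h\le1 .
\end{equation}

\section{Zeros of the generating polynomial}\label{s:ly}

Let $\mathbb D$ be the open unit disc. The next lemma interpolates between a polynomial and a multiple of its Asano contraction $g_0+g_3w$.

\begin{lemma}\label{l:step}
Suppose $g(v,w)=g_0+g_1v+g_2w+g_3vw$ has no zero in $\mathbb D^2$, and let $0\le q\le1$. Then
\[
\tilde g(v,w)=(1-q)\,g(v,w)+q\,(1+v)(g_0+g_3w)
\]
has no zero in $\mathbb D^2$.
\end{lemma}

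\begin{proof}
We may assume $g_0=1$. We first recall why
\begin{equation}\label{e:tetra}
|g_1-\bar g_2g_3|+|g_2-\bar g_1g_3|\le1-|g_3|^2 ,
\end{equation}
an inequality known from the study of the tetrablock \cite{AWY}. For $|\lambda|=|\mu|=1$, factor $g(\lambda\zeta,\mu\zeta)=(1+c_1\zeta)(1+c_2\zeta)$, where $|c_1|,|c_2|\le1$. Computing $c_1+c_2-(\bar c_1+\bar c_2)c_1c_2$ in two ways gives
\[
\lambda(g_1-\bar g_2g_3)+\mu(g_2-\bar g_1g_3)=c_1(1-|c_2|^2)+c_2(1-|c_1|^2).
\]
The right side has modulus at most $(|c_1|+|c_2|)(1-|c_1c_2|)\le1-|c_1c_2|^2=1-|g_3|^2$. Maximizing over $\lambda,\mu$ proves \eqref{e:tetra}.

Put $\alpha=1+g_2w$, $\beta=g_1+g_3w$ and $\gamma=1+g_3w$. Since $g=\alpha+\beta v$, we have $|g_2|\le1$, and $|\beta|\le|\alpha|$ for $|w|\le1$. Moreover $\tilde g=\tilde\alpha+\tilde\beta v$, where $\tilde\alpha=(1-q)\alpha+q\gamma$ and $\tilde\beta=(1-q)\beta+q\gamma$. For $|w|=1$, \eqref{e:tetra} gives
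\[
\re[\bar\gamma(\alpha-\beta)]=1-|g_3|^2-\re(g_1-\bar g_2g_3)+\re[w(g_2-\bar g_1g_3)]\ge0,
\]
and therefore
\[
|\tilde\alpha|^2-|\tilde\beta|^2=(1-q)^2(|\alpha|^2-|\beta|^2)+2q(1-q)\re[\bar\gamma(\alpha-\beta)]\ge0 .
\]
As $|g_2|,|g_3|\le1$, the function $\tilde\alpha$ has no zero in $\mathbb D$. The rational function $\tilde\beta/\tilde\alpha$ is bounded by $1$ on the circle, so it has no pole there either. The maximum principle gives $|\tilde\beta|\le|\tilde\alpha|$ in $\mathbb D$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ly}]
In a finite scheme let $Q_k(w)=\E\prod_{x\notin\xi_k}(1+w_x)$. Clearly $Q_0$ has no zero in $\mathbb D^V$. After a move from $a$ to $b$, the site $a$ is empty, and $b$ is empty exactly when both sites were empty before. Fix the variables other than $v=w_{a_k}$ and $w=w_{b_k}$. Then $Q_k$ is obtained from $Q_{k-1}$ by the operation of Lemma \ref{l:step}. So no $Q_k$ vanishes in $\mathbb D^V$.

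The substitution $z_x=1/(1+w_x)$ maps $\mathbb D$ onto $\{\re z>1/2\}$, and $\E\prod_{x\in\xi_k}z_x=Q_k(w)\prod_{x\in V}z_x$. Setting $z_x=1$ outside $A$ proves the theorem for finite schemes. It passes to limits by Hurwitz's theorem, because all the polynomials equal $1$ at $z\equiv1$.
\end{proof}

We write $\kappa(\cdot,\dots,\cdot)$ for joint cumulants.

\begin{corollary}\label{c:cum}
For each $k\ge0$ there is an absolute constant $C_k$ such that, for all $x$ and all finitely supported $g_1,\dots,g_k:V\to[-1,1]$,
\[
\sum_y\big|\kappa\big(\xi_t(x),\xi_t(y),\xi_t(g_1),\dots,\xi_t(g_k)\big)\big|\le C_kP_t(x).
\]
\end{corollary}

\begin{proof}
Fix a finite $A\ni x$, and consider complex $h$ supported on $A$ with $\|h\|_\infty<2/5$. Then $|e^h-1|<1/2$, so $\Psi(h)=\log\E e^{\xi_t(h)}$ is analytic. Let $h'$ be $h$ with its value at $x$ set to zero, and put
\[
\varpi(h)=\E[\xi_t(x)e^{\xi_t(h')}]\big/\E e^{\xi_t(h')}.
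\]
By Theorem \ref{t:ly}, $1+(z-1)\varpi\ne0$ for $\re z>1/2$. This means that $|\varpi-1|\le1$, and in particular $\re\varpi\ge0$. Since $\varpi(0)=P_t(x)$, Carath\'eodory's inequality along complex lines gives $|\varpi(h)|\le3P_t(x)$ for $\|h\|_\infty\le1/5$. For such $h$, using $|\varpi|\le2$ in the denominator,
\[
\left|\frac{\partial\Psi}{\partial h(x)}\right|=\left|\frac{e^{h(x)}\varpi}{1+(e^{h(x)}-1)\varpi}\right|\le7P_t(x).
\]
Cauchy's estimate now gives $|\kappa(\xi_t(x),\xi_t(g_0),\dots,\xi_t(g_k))|\le C_kP_t(x)$ whenever all $g_i$ map $A$ to $[-1,1]$ and vanish elsewhere. Choose the signs of $g_0$ to match those of the summands, and let $A\uparrow V$.
\end{proof}

\section{A general framework: the variance under exponential tilting}\label{s:tilt}

In this section all constants, including those in $O(\cdot)$, are absolute.

\begin{prop}\label{p:tilt}
There are $\theta_0>0$ and $C$ such that the following holds for every CRW. Let $F=\sum_j\xi_{t_j}(f_j)$ be a finite sum, where the $f_j$ are real, finitely supported and satisfy $\sum_j\|f_j\|_\infty\le1$. Put
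\[
\psi(\theta)=\log\E e^{\theta(F-\E F)},\qquad\sigma^2=\Var F,\qquad\mu=\sum_j\E\xi_{t_j}(|f_j|).
\]
Then for real $|\theta|\le\theta_0$,
\[
|\psi''(\theta)-\sigma^2|\le C|\theta|(\sigma^2+\mu).
\]
If $F=|\xi_t\cap A|$, the term $\mu$ may be omitted.
\end{prop}

Since $F$ is bounded, by Section \ref{ss:scheme} we may work in a finite scheme, with $F=\sum_{k=0}^L\xi_k(f_k)$. Let $\Omega$ be the set of possible trajectories $(\xi_0,\dots,\xi_L)$, and let $\F_k=\sigma(\xi_0,\dots,\xi_k)$. Let $\P_\theta$ be the law on $\Omega$ with density proportional to $e^{\theta F}$, so that $\psi''(\theta)=\Var_\theta F$. Step $k$ is \emph{active} if $a_k\in\xi_{k-1}$. At an active step, $\omega_k$ can be read from the trajectory.

\subsection{Removing one or two particles}
Label the initial particles by their sites. When a collision occurs at step $k$, both labels die and the merged particle is born with a new label, indexed by $k$. An active step $k$ \emph{belongs to} the label that is at $a_k$ at time $k-1$.

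Let $I_i$ be the sum of $f_k$ at the position of $i$, over the times $k$ at which $i$ is alive. It is zero if $i$ is never born. Thus
\[
F=\sum_iI_i,\qquad|I_i|\le1 .
\]
For $i\ne j$, put $J_{ij}=I_l$ if $i$ and $j$ collide with each other and produce the label $l$, and put $J_{ij}=0$ otherwise. For each $i$ there is at most one $j$ with $J_{ij}\ne0$.

\begin{lemma}\label{l:remove}
Condition on $\F_{k-1}$, and suppose that step $k$ belongs to $i$. Then $\omega_k$ is independent of $F-I_i$. If $j\ne i$ has been born by time $k-1$, then $\omega_k$ is also independent of $F-I_i-I_j-J_{ij}$.
\end{lemma}

\begin{proof}
Restart the scheme at time $k-1$ with particle $i$ deleted, using the same coins, and call the result $\xi'$. It does not depend on $\omega_k$, because $a_k\notin\xi'_{k-1}$. For $l\ge k$, the set $\xi_l\setminus\xi'_l$ consists of the position of $i$ if $i$ is still alive, and is empty otherwise. Hence $F-I_i$ is the sum of an $\F_{k-1}$-measurable variable and $\sum_{l\ge k}\xi'_l(f_l)$. This proves the first claim.

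If $j$ is dead at time $k-1$, then $I_j$ is known and $J_{ij}=0$, so the second claim follows from the first. If $j$ is alive, delete both $i$ and $j$. Now $\xi_l\setminus\xi'_l$ consists of the particles which have no ancestor at time $k-1$ other than $i$ and $j$. These carry the label $i$, the label $j$, or the label produced by a collision of $i$ with $j$. The same argument applies.
\end{proof}

\subsection{An approximate isometry}
Let $\mathcal H$ be the space of real sequences $c=(c_k)_{k\le L}$ such that $c_k$ is $\F_{k-1}$-measurable and vanishes when step $k$ is not active. Give it the inner product
\[
\langle c,c'\rangle_\theta=\E_\theta\sum_kc_kc'_k\,q_k(1-q_k).
\]
For $c\in\mathcal H$ define
\[
Z_i=\sum_{k\text{ belongs to }i}c_k(\omega_k-q_k),\qquad D(c)=\sum_iZ_ie^{-\theta I_i}.
\]
By Lemma \ref{l:remove}, $\E[Z_i\phi(F-I_i)]=0$ for every function $\phi$. Taking $\phi(x)=e^{\theta x}$ and $\phi(x)=xe^{\theta x}$ gives
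\begin{equation}\label{e:ibp}
\E_\theta[Z_ie^{-\theta I_i}]=0,\qquad\E_\theta[D(c)F]=\sum_i\E_\theta[Z_ie^{-\theta I_i}I_i].
\end{equation}

\begin{lemma}\label{l:iso}
If $|\theta|$ is below an absolute constant, then
\begin{equation}\label{e:iso}
\sum_i\E_\theta Z_i^2=(1+O(\theta))\|c\|_\theta^2,\qquad\E_\theta D(c)^2=(1+O(\theta))\|c\|_\theta^2 ,
\end{equation}
and $D$ maps $\mathcal H$ onto the space of functions on $\Omega$ with $\P_\theta$-mean zero.
\end{lemma}

\begin{proof}
Let $S_i=\sum_{k\text{ belongs to }i}c_k^2q_k(1-q_k)$. The difference $Z_i^2-S_i$ is a sum over the steps $k$ belonging to $i$ of increments which, given $\F_{k-1}$, are functions of $\omega_k$ with $\P$-mean zero. Lemma \ref{l:remove} gives $\E_\theta[(Z_i^2-S_i)e^{-\theta I_i}]=0$. Since $e^{-\theta I_i}=1+O(\theta)$, the first estimate follows.

For $i\ne j$, expand $Z_iZ_j$ as a sum over pairs of distinct steps. Apply the second part of Lemma \ref{l:remove} at the later step of each pair. This gives
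\[
\E_\theta\big[Z_iZ_je^{-\theta(I_i+I_j+J_{ij})}\big]=0 .
\]
Consequently
\[
\E_\theta D(c)^2=\sum_i\E_\theta[Z_i^2e^{-2\theta I_i}]+\E_\theta\sum_{i\ne j}Z_iZ_je^{-\theta(I_i+I_j)}(1-e^{-\theta J_{ij}}).
\]
The pairs with $J_{ij}\ne0$ form a matching. The last sum is therefore at most $C|\theta|\sum_iZ_i^2$ in absolute value, which proves the second estimate.

In particular $D$ is injective for small $\theta$, and its range consists of centered functions by \eqref{e:ibp}. The histories of the scheme form a tree with set of leaves $\Omega$. A history has two children if the next step is active, and one otherwise. So $\dim\mathcal H$, which is the number of branch points, equals $|\Omega|-1$. Surjectivity follows.
\end{proof}

\subsection{From entropy to the central limit theorem}

\begin{proof}[Proof of Proposition \ref{p:tilt}]
The relative entropy of $\P_\theta$ with respect to $\P$ is $H(\theta)=\theta\psi'(\theta)-\psi(\theta)$. At an active step put
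\[
\tilde q_k=\P_\theta(\omega_k=1\mid\F_{k-1}),\qquad c^*_k=\frac{\tilde q_k-q_k}{q_k(1-q_k)},
\]
and put $c_k^*=0$ at the other steps. If step $k$ belongs to $i$, Lemma \ref{l:remove} shows that $\E[e^{\theta F}\mid\F_{k-1},\omega_k]$ is within a factor $e^{|\theta|}$ of $\E[e^{\theta(F-I_i)}\mid\F_{k-1}]$. Hence $\tilde q_k/q_k$ and $(1-\tilde q_k)/(1-q_k)$ are both $1+O(\theta)$. By Taylor's formula, the relative entropy of Bernoulli$(\tilde q_k)$ with respect to Bernoulli$(q_k)$ is $(\tilde q_k-q_k)^2/(2x(1-x))$ for some $x$ between $q_k$ and $\tilde q_k$. The chain rule for entropy now gives
\begin{equation}\label{e:entropy}
\|c^*\|_\theta^2=(1+O(\theta))\,2H(\theta).
\end{equation}

For any $c\in\mathcal H$, the definition of $c^*$ and \eqref{e:ibp} give
\[
\langle c,c^*\rangle_\theta=\sum_i\E_\theta Z_i=\sum_i\E_\theta\big[Z_ie^{-\theta I_i}(e^{\theta I_i}-1)\big].
\]
For $|I|\le1$ we have $e^{\theta I}-1=(e^\theta-1)I+O(\theta^2|I(1-I)|)$. Put $M=\E_\theta\sum_iI_i^2(1-I_i)^2$. By \eqref{e:ibp}, \eqref{e:iso} and the Cauchy--Schwarz inequality,
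\[
\langle c,c^*\rangle_\theta=(e^\theta-1)\,\E_\theta[D(c)F]+O\big(\theta^2\sqrt M\,\|c\|_\theta\big).
\]
Take the supremum over $\|c\|_\theta\le1$. By Lemma \ref{l:iso}, the supremum of $|\E_\theta[D(c)F]|$ is $(1+O(\theta))\sqrt{\Var_\theta F}$. Together with \eqref{e:entropy}, this yields
\[
\sqrt{2H(\theta)}=(1+O(\theta))\,|\theta|\sqrt{\psi''(\theta)}+O(\theta^2\sqrt M).
\]
Let $y(\theta)=2H(\theta)/\theta^2$, which is smooth with $y(0)=\sigma^2$. The last display implies
\begin{equation}\label{e:closed}
|\psi''(\theta)-y(\theta)|\le C|\theta|\,(y(\theta)+M).
\end{equation}

If $F=|\xi_L\cap A|$, then every $I_i$ is $0$ or $1$, so $M=0$. In general, put $\bar F=\sum_k\xi_k(|f_k|)$. H\"older's inequality with weights $\|f_k\|_\infty$ and \eqref{e:neg3} give $\log\E e^{\bar F}\le2\mu$. By the entropy inequality,
\[
M\le4\E_\theta\bar F\le4\big(H(\theta)+\log\E e^{\bar F}\big)\le C(y(\theta)+\mu).
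\]

Finally $H'=\theta\psi''$, so $y'=2(\psi''-y)/\theta$. By \eqref{e:closed}, $|y'|\le C(y+\mu)$. Gr\"onwall's inequality gives $|y(\theta)-\sigma^2|\le C|\theta|(\sigma^2+\mu)$, and another use of \eqref{e:closed} finishes the proof. When $M=0$, the term $\mu$ never appears.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clt}]
Take $F=N$ and assume $\theta_0<2/5$. By Theorem \ref{t:ly}, $\psi$ extends analytically to the complex disc $|\theta|<2/5$. By Proposition \ref{p:tilt},
\[
\re\psi(\theta)\le\psi(\re\theta)\le C\sigma^2\qquad\text{for }|\theta|\le\theta_0 .
\]
Since $\psi(0)=0$, the Borel--Carath\'eodory inequality bounds the $k$-th Taylor coefficient of $\psi$ by $2C\sigma^2\theta_0^{-k}$. This is the cumulant bound.

It follows that, for a small absolute $c$ and real $|x|\le c\sigma$,
\[
|\psi(\mathrm ix/\sigma)+x^2/2|\le C|x|^3/\sigma\le x^2/4 .
\]
On this range the characteristic function of $(N-\E N)/\sigma$ differs from $e^{-x^2/2}$ by at most $C|x|^3e^{-x^2/4}/\sigma$. Esseen's smoothing inequality gives the bound $C/\sigma$.

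Conversely, $N$ is integer valued, so by Chebyshev's inequality it has an atom of mass at least $3/(16\sigma+4)$. The Kolmogorov distance is at least half of this. So it tends to zero only if $\sigma\to\infty$, and the rate $1/\sigma$ is optimal.
\end{proof}

\section{Estimates in the mean field regime}\label{s:mf}

We now assume \eqref{M1}--\eqref{M3}, and rescale time so that $t=1$. Fix $0<s_0<s_1$. We study one step, from time $s\in[s_0,s_1]$ to time $s+\ep$, where $s$ and $\ep\in(0,1]$ stay fixed as $n\to\infty$. Unless stated otherwise,
\[
0\le f\le1,\qquad\|f\|_1\le\ell .
\]
All bounds are asserted for large $n$, uniformly in $f$ and $\ell$. Constants in $C$ and $O(\cdot)$ may depend on $s_0$, $s_1$ and the sequence of chains, but not on $s$ or $\ep$. Terms $o(\cdot)$ may depend on $s$ and $\ep$. Since $P_s\le p_{s-s_0}P_{s_0}$, condition \eqref{M3} gives $\sup_xP_s(x)\le C\rho$ for all $s\ge s_0$.

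\subsection{Meetings of independent walks}
Let $\Lambda=\sum_x\P_x$, regarded as a measure on paths indexed by $[0,\ep]$. It is invariant under time reversal, and each of its one-time marginals is counting measure. Write $\gamma\bowtie\gamma'$ if two paths are at the same site at some time. Independent walks almost surely do not jump together, so reversal preserves this relation. Put
\[
W(\gamma)=\Lambda(\{\gamma':\gamma'\bowtie\gamma\}),\qquad\W_\ep=\sup_x\E_xW .
\]
By \eqref{M1}, $\rho\,\E_xW\to2\ep$ uniformly in $x$. We define $W$ in the same way for the restriction of a path to a subinterval, and it is subadditive over intervals. By reversal, for $\phi\ge0$,
\begin{equation}\label{e:rev}
\int f(\gamma_\ep)\,\phi(W(\gamma))\,\Lambda(\mathrm d\gamma)=\sum_zf(z)\,\E_z\phi(W).
\end{equation}

\begin{lemma}\label{l:W}
\textup{(a)} $\sup_x\E_xW^k\le k!\,\W_\ep^k$ for $k\ge1$.

\textup{(b)} $\sup_x\E_x|\rho W-2\ep|\to0$.

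\textup{(c)} Given $\gamma^0$, the $\Lambda^{\otimes k}$-measure of the tuples $(\gamma^1,\dots,\gamma^k)$ for which the graph of $\bowtie$ on $\gamma^0,\dots,\gamma^k$ is connected is at most $C_k(\W_\ep+W(\gamma^0))^k$.
\end{lemma}

\begin{proof}
(a) The moment $\E_xW^k$ is the $\P_x\otimes\Lambda^{\otimes k}$-measure of the event that $k$ paths all meet $\gamma$. Choose one that meets it first, say at time $\tau$. The others contribute at most $W(\gamma|_{[\tau,\ep]})^{k-1}$. By the strong Markov property, $\E_xW^k\le k\W_\ep\sup_y\E_yW^{k-1}$.

(b) Split $[0,\ep]$ into $j$ equal intervals. Subadditivity, the Markov property and (a) give
\[
\E_x(\rho W)^2\le\big(j(j-1)+2j\big)(\rho\W_{\ep/j})^2\to4\ep^2(1+1/j).
\]
Since $j$ is arbitrary and $\rho\,\E_xW\to2\ep$, the variance of $\rho W$ tends to zero uniformly in $x$.

(c) Let $\tau\le\tau'$ be the first and last times at which $\gamma'$ meets a given path $\gamma$. Then $W(\gamma')\le W(\gamma'|_{[\tau,\ep]})+W(\gamma'|_{[0,\tau']})$. Apply the strong Markov property at $\tau$ to the first term, and do the same for the reversed path and the second term. With (a), this gives
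\[
\int\1[\gamma'\bowtie\gamma]\,W(\gamma')^j\,\Lambda(\mathrm d\gamma')\le2^jj!\,\W_\ep^j\,W(\gamma).
\]
Now fix a spanning tree rooted at $\gamma^0$, integrate from the leaves using this bound, and sum over the trees.
\end{proof}

Let $\eta=\xi_s$. Let $X^x$ be the position at time $s+\ep$ of a particle placed at $x$ at time $s$ and moved by the clocks. The family $(X^x)$ is independent of $\eta$. For a finite nonempty $B$, put $Y_B=f(z)$ if $X^x=z$ for all $x\in B$, and $Y_B=0$ if these positions are not all equal. Put
\[
K(B)=\E Y_B,\qquad K(x,y)=K(\{x,y\})\,\1[x\ne y].
\]
Note that $K(\{x\})=p_\ep f(x)$ and $\sum_yK(x,y)\le\W_\ep\le C/\rho$.

\begin{lemma}\label{l:K}
\textup{(a)} For $k\le6$, each of the sums
\[
\sum_{|B|=k}K(B),\qquad\sum_{\substack{|B\cup B'|=k\\B\cap B'\ne\emptyset}}K(B)K(B'),\qquad\sum_{|B\cup B'|=k}|\Cov(Y_B,Y_{B'})|
\]
is at most $C\ell(\ep/\rho)^{k-1}$.

\textup{(b)} $\sum_x|\rho\sum_yK(x,y)-2\ep\,p_\ep f(x)|=o(\ell)$.

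\textup{(c)} We can write $K(x,y)=K_0(x,y)+K_1(x,y)$, with both kernels symmetric and nonnegative, so that
\[
\sup K_0=o(1),\qquad\sum_x\sup_yK_0(x,y)=o(\ell),\qquad\sum_{x,y}K_1(x,y)=o(\ell/\rho).
\]

\textup{(d)} $\sum_{|B|=k}K(B)^2=o(\ell\rho^{1-k})$ for $k=2,3$.
\end{lemma}

\begin{proof}
(a) Construct finitely many coalescing particles from independent walks, using an order of priority: each group of merged particles follows the walk of its first member. If $Y_B\ne0$, then the walks from $B$ are connected under $\bowtie$, and $Y_B$ is the value of $f$ at the endpoint of the first walk. Lemma \ref{l:W}(a),(c) and \eqref{e:rev} bound the first sum.

For the second sum, fix $B$, the set $B\cap B'$, and a point $x$ in it. Bound $K(B')$ by the probability that $\{x\}\cup(B'\setminus B)$ coalesces. By Lemma \ref{l:W}, the sum of this over the sets $B'\setminus B$ of size $j$ is at most $C\W_\ep^j$. Then sum over $B$.

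In the third sum, intersecting pairs are covered by the first two sums, since $Y_BY_{B'}\le Y_{B\cup B'}$ for them. For disjoint pairs, give $B$ priority over $B'$. Let $\tilde Y_{B'}$ be computed from the walks of $B'$ alone. Then
\[
\Cov(Y_B,Y_{B'})=\E[Y_B(Y_{B'}-\tilde Y_{B'})].
\]
If the integrand is nonzero, then the walks from $B$ lie in one component of $\bowtie$, so do the walks from $B'$, and some walk from $B$ meets one from $B'$. So the whole graph is connected, and we conclude as for the first sum.

(b) We have $\sum_yK(x,y)=\E_x[f(\gamma_\ep)W]-p_\ep f(x)$. Apply \eqref{e:rev}, Lemma \ref{l:W}(b) and $\rho\to0$.

(c) By symmetry, $\sup_{x,y}p_\delta(x,y)=\sup_xp_\delta(x,x)$. By \eqref{M1} and \eqref{M2}, we can choose $\delta=\delta_n\to0$ so slowly that $\rho\W_\delta\to0$ and $\sup p_\delta=o(\rho)$. Let $K_1$ be the contribution of pairs that coalesce within time $\delta$, and let $K_0$ be the rest. Then \eqref{e:rev} on $[0,\delta]$, applied to $p_{\ep-\delta}f$, gives $\sum K_1\le\ell\W_\delta$. At time $\delta$, the law of the walk from $y$ is at most $\sup p_\delta$ times counting measure. Therefore
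\[
K_0(x,y)\le(\sup p_\delta)\,\E_x[f(\gamma_\ep)W],
\]
which gives both bounds on $K_0$.

(d) Use (a) and (c) together with $K(x,y)^2\le K(x,y)\sup K_0+K_1(x,y)$ and
\[
K(\{x,y,z\})^2\le K(\{x,y,z\})\sup K_0+\P_{x,z}(\RM\le\ep)\,K_1(x,y).\qedhere
\]
\end{proof}

\subsection{Linearizing the number of collisions}
Put $\bar\eta(x)=\eta(x)-P_s(x)$ and
\[
T=\sum_{x,y}K(x,y)\,\bar\eta(x)\bar\eta(y).
\]
The next lemma is a form of the Boltzmann--Gibbs principle.

\begin{lemma}\label{l:BG}
$\E T=o(\rho\ell)$ and $\Var T=o(\rho\ell)$.
\end{lemma}

\begin{proof}
Write $T=T_0+T_1$ according to $K=K_0+K_1$. Let $\Gamma(x,y)=\Cov(\eta(x),\eta(y))$. Corollary \ref{c:cum} gives $\sum_y|\Gamma(x,y)|\le C\rho$, and Lemma \ref{l:neg} gives $|\Gamma(x,y)|\le C\rho^2$ for $x\ne y$. Hence
\[
|\E T|\le C\rho\sum_x\sup_yK_0(x,y)+C\rho^2\sum K_1=o(\rho\ell).
\]

Expand $T_1$ into a quadratic, a linear and a constant term in $\eta$. By \eqref{e:neg1} and \eqref{e:neg2},
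\[
\Var T_1\le C\rho^2\sum_{x,y}K_1(x,y)^2+C\rho^3\sum_x\Big(\sum_yK_1(x,y)\Big)^2\le C\rho^2\sum K_1=o(\rho\ell).
\]

For $T_0$, let $(\varsigma(z))_{z\in V}$ be independent uniform signs, independent of everything else. For all $x',y'$,
\[
K(x',y')=\E[f(X^{x'})\varsigma(X^{x'})\cdot\varsigma(X^{y'})]-\E[p_\ep f(x')\varsigma(x')\cdot\varsigma(y')].
\]
Thus $K$ is a difference of two averages of products $g_1(x')g_2(y')$ with $|g_1|,|g_2|\le1$. Write $\kappa_{xyx'y'}$ for the joint cumulant of $\eta$ at these four sites. Corollary \ref{c:cum} gives
\[
\sum_y\Big|\sum_{x',y'}K(x',y')\,\kappa_{xyx'y'}\Big|\le C\rho ,
\]
first with $x',y'$ restricted to a finite set, and then in general because $K$ is summable. We also have
\[
\sum_{y,x',y'}K(x',y')\,|\Gamma(x,x')|\,|\Gamma(y,y')|\le C\rho\cdot\W_\ep\cdot C\rho\le C\rho .
\]
Since
\[
\Cov\big(\bar\eta(x)\bar\eta(y),\bar\eta(x')\bar\eta(y')\big)=\kappa_{xyx'y'}+\Gamma(x,x')\Gamma(y,y')+\Gamma(x,y')\Gamma(y,x'),
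\]
it follows that $|\Cov(T_0,T)|\le C\rho\sum_x\sup_yK_0(x,y)=o(\rho\ell)$. Therefore
\[
\Var T\le o(\rho\ell)+\sqrt{\Var T_1\,\Var T},
\]
and the lemma follows.
\end{proof}

Let $m(z)=|\{x\in\eta:X^x=z\}|$, and put
\[
U_k=\sum_zf(z)\binom{m(z)}k=\sum_{|B|=k}\eta[B]\,Y_B,\qquad R=\sum_zf(z)\binom{(m(z)-1)_+}3 .
\]
By inclusion-exclusion,
\begin{equation}\label{e:ie}
\xi_{s+\ep}(f)=S-R,\qquad\text{where }S=U_1-U_2+U_3\text{ and }0\le R\le U_3 .
\end{equation}
By \eqref{e:neg1} and Lemma \ref{l:K}(a), $\E U_k\le C\ep^{k-1}\rho\ell$ for $k\le6$. By Lemma \ref{l:neg}(b), the summands of $R$ are nonpositively correlated. Since $\binom{(m-1)_+}3^2\le C\binom m4+C\binom m6$, we get
\begin{equation}\label{e:R}
\Var R\le C\,\E(U_4+U_6)\le C\ep^3\rho\ell .
\end{equation}
Lemma \ref{l:BG} gives
\begin{equation}\label{e:U2}
\E U_2=\frac12\sum_{x,y}K(x,y)P_s(x)P_s(y)+o(\rho\ell).
\end{equation}

\subsection{The density}

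\begin{proof}[Proof of Theorem \ref{t:field}(a)]
Let $\nu=P_s/\rho$, $a_s=\inf\nu$ and $b_s=\sup\nu$. Take $f=\1_{\{z\}}$ and $\ell=1$. By \eqref{e:ie} and \eqref{e:U2},
\[
P_{s+\ep}(z)/\rho=p_\ep\nu(z)-\frac\rho2\sum_{x,y}K(x,y)\nu(x)\nu(y)+O(\ep^2).
\]
We have
\[
b_s(\nu(x)+\nu(y))-b_s^2\le\nu(x)\nu(y)\le\tfrac12(\nu(x)^2+\nu(y)^2).
\]
By the symmetry of $K$ and Lemma \ref{l:K}(b), it follows that
\[
p_\ep(\nu-\ep\nu^2)(z)-C\ep^2\le P_{s+\ep}(z)/\rho\le(1-2\ep b_s)\,p_\ep\nu(z)+\ep b_s^2+C\ep^2 .
\]
For small $\ep$ we have $2\ep b_s\le1$, and so
\[
a_{s+\ep}\ge a_s-\ep a_s^2-C\ep^2,\qquad b_{s+\ep}\le b_s-\ep b_s^2+C\ep^2 .
\]

The number of initial particles located at $z$ at time $s_0$ has mean $1$. By \eqref{e:rev}, its second moment is at most $\W_{s_0}$. Hence $P_{s_0}(z)\ge1/\W_{s_0}$, and $\liminf a_{s_0}\ge1/(2s_0)$.

Iterate the two inequalities from $s_0$ to $u$. Let $n\to\infty$ and then $\ep\to0$. Comparison with the equation $y'=-y^2$ gives
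\[
\frac1{u+s_0}\le\liminf a_u\le\limsup b_u\le\frac1{u-s_0}.
\]
Now let $s_0\to0$.
\end{proof}

\subsection{The covariance}
Put $\cE(f)=\|f\|_2^2-\|p_\ep f\|_2^2=\int(f(\gamma_\ep)-p_\ep f(\gamma_0))^2\,\Lambda(\mathrm d\gamma)$.

\begin{prop}\label{p:step}
We have
\begin{equation}\label{e:lin}
\Var\Big(\E[\xi_{s+\ep}(f)\mid\eta]-\big(1-\tfrac{2\ep}s\big)\eta(p_\ep f)\Big)=O(\ep^3\rho\ell)
\end{equation}
and
\begin{equation}\label{e:rec}
\frac{\Var\xi_{s+\ep}(f)}\rho=\Big(1-\frac{2\ep}s\Big)^2\frac{\Var\eta(p_\ep f)}\rho+\frac{\cE(f)}s+\frac{\ep\|f\|_2^2}{s^2}+O\big(\ep^{1/2}\cE(f)+\ep^{3/2}\ell\big).
\end{equation}
\end{prop}

\begin{proof}
We have $\E[U_1\mid\eta]=\eta(p_\ep f)$. Up to an additive constant,
\[
\E[U_2\mid\eta]=\tfrac12T+\eta(h),\qquad h(x)=\sum_yK(x,y)P_s(y).
\]
By Theorem \ref{t:field}(a) and Lemma \ref{l:K}(b), the function $h-\frac{2\ep}sp_\ep f$ is bounded and has $\ell^1$ norm $o(\ell)$. By \eqref{e:neg1} and Lemma \ref{l:BG}, the variance of $\E[U_2\mid\eta]-\frac{2\ep}s\eta(p_\ep f)$ is therefore $o(\rho\ell)$.

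Next apply \eqref{e:neg2} to $\E[U_3\mid\eta]$. The terms with $B\ne B'$ have $|B\cup B'|\ge4$, and contribute $O(\ep^3\rho\ell)$ by Lemma \ref{l:K}(a). The terms with $B=B'$ contribute $o(\rho\ell)$ by Lemma \ref{l:K}(d). This proves \eqref{e:lin} with $S$ in place of $\xi_{s+\ep}(f)$. By \eqref{e:R}, it also proves \eqref{e:lin} as stated.

The variances of $\xi_{s+\ep}(f)$ and $\eta(p_\ep f)$ are $O(\rho\ell)$. So \eqref{e:R} and the law of total variance give
\[
\Var\xi_{s+\ep}(f)=\big(1-\tfrac{2\ep}s\big)^2\Var\eta(p_\ep f)+\E\Var(S\mid\eta)+O(\ep^{3/2}\rho\ell),
\]
where
\[
\E\Var(S\mid\eta)=\sum_{1\le|B|,|B'|\le3}(-1)^{|B|+|B'|}\,\E\eta[B\cup B']\,\Cov(Y_B,Y_{B'}).
\]
We divide this sum into four groups.

The terms with $|B\cup B'|\ge3$ contribute $O(\ep^2\rho\ell)$, by Lemma \ref{l:K}(a).

The terms with $B=B'=\{x\}$ contribute $\sum_xP_s(x)\Var f(X^x)=\rho\,\cE(f)/s+o(\rho\ell)$.

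For the terms with $B=B'$ of size two, write $\Var Y_B=\E Y_B^2-K(B)^2$. The squares $K(B)^2$ contribute $o(\rho\ell)$ by Lemma \ref{l:K}(d). What remains is $\E U_2$ for the function $f^2$. By \eqref{e:U2}, Theorem \ref{t:field}(a) and Lemma \ref{l:K}(b), it equals $\ep\rho s^{-2}\|f\|_2^2+o(\rho\ell)$.

Up to exchanging $B$ and $B'$, the remaining terms have $B=\{x\}$ and $B'\in\{\{y\},\{x,y\}\}$ with $y\ne x$. Take independent walks $\gamma,\gamma'$ from $x,y$, and give priority to $x$. Off the event $\gamma\bowtie\gamma'$, the variable $Y_{B'}$ equals $f(\gamma'_\ep)$ in the first case and $0$ in the second. Both are independent of $\gamma$. Hence
\[
|\Cov(Y_B,Y_{B'})|\le\E\Big[|f(\gamma_\ep)-p_\ep f(x)|\,\big(f(\gamma_\ep)+f(\gamma'_\ep)\big)\,\1[\gamma\bowtie\gamma']\Big].
\]
By the Cauchy--Schwarz inequality and \eqref{e:rev}, the sum of this over $x,y$ is at most
\[
\Big(\int(f(\gamma_\ep)-p_\ep f(\gamma_0))^2\,W(\gamma)\,\Lambda(\mathrm d\gamma)\Big)^{1/2}(4\ell\W_\ep)^{1/2}.
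\]
The square in the integrand is at most $f(\gamma_\ep)+p_\ep f(\gamma_0)$. So by Lemma \ref{l:W}(b) and \eqref{e:rev}, the integral equals $2\ep\cE(f)/\rho+o(\ell/\rho)$. After multiplication by $C\rho^2$, this group contributes at most
\[
C\rho\,\ep\sqrt{\cE(f)\ell}+o(\rho\ell)\le C\rho\big(\ep^{1/2}\cE(f)+\ep^{3/2}\ell\big).
\]
Adding the four groups proves \eqref{e:rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:field}(b) and (c)]
Let $0\le f\le1$. For $s\le u$ put
\[
\phi(s)=\|p_{u-s}f\|_2^2,\qquad\mathcal V(s)=s^4\rho^{-1}\Var\xi_s(p_{u-s}f).
\]
The function $\phi$ is continuous, nondecreasing and at most $\ell$. Apply \eqref{e:rec} to $p_{u-s-\ep}f$, for which $\cE=\phi(s+\ep)-\phi(s)$. Since $(s+\ep)^4(1-2\ep/s)^2=s^4+O(\ep^2)$, we obtain
\[
\mathcal V(s+\ep)-\mathcal V(s)=\big(s^3+O(\ep^{1/2})\big)\big(\phi(s+\ep)-\phi(s)\big)+\ep s^2\phi(s+\ep)+O(\ep^{3/2}\ell).
\]
Sum over a partition of $[s_0,u]$ of mesh $\ep$, and integrate by parts:
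\begin{align*}
\mathcal V(u)-\mathcal V(s_0)&=\int_{s_0}^us^3\dd\phi(s)+\int_{s_0}^us^2\phi(s)\dd s+O(\ep^{1/2}\ell)\\
&=u^3\phi(u)-s_0^3\phi(s_0)-2\int_{s_0}^us^2\phi(s)\dd s+O(\ep^{1/2}\ell).
\end{align*}
By \eqref{e:neg1} and part (a), $\mathcal V(s_0)\le3s_0^3\ell$ for large $n$. Let $n\to\infty$, then $\ep\to0$, then $s_0\to0$. This gives
\[
\frac{\Var\xi_u(f)}\rho=\frac{\|f\|_2^2}u-\frac2{u^4}\int_0^us^2\langle f,p_{2(u-s)}f\rangle\dd s+o(\ell).
\]
Polarization proves (b) for $u=v$ and $f,g\ge0$.

For $s\ge u$, the Markov property and \eqref{e:lin} give
\[
\Cov(\xi_u(f),\xi_{s+\ep}(g))=\big(1-\tfrac{2\ep}s\big)\Cov(\xi_u(f),\xi_s(p_\ep g))+O(\ep^{3/2}\rho\ell).
\]
Iterating over $[u,v]$ and letting $\ep\to0$ after $n\to\infty$, we get
\[
\Cov(\xi_u(f),\xi_v(g))=(u/v)^2\Cov(\xi_u(f),\xi_u(p_{v-u}g))+o(\rho\ell).
\]
This proves (b) for $f,g\ge0$, and the general case follows by linearity.

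For (c), apply Proposition \ref{p:tilt} to $F=\sum_j\lambda_j\xi_{u_j}(f_j)$ with $\sum_j|\lambda_j|\le1$. Here $\sigma^2+\mu=O(\rho\ell)$. For every fixed real $\theta$,
\[
\psi\big(\theta/\sqrt{\rho\ell}\big)=\frac{\theta^2\sigma^2}{2\rho\ell}+O\big(|\theta|^3(\rho\ell)^{-1/2}\big).
\]
So the moment generating function of the vector converges to that of the Gaussian limit.
\end{proof}

\section{Transitive Markov chains and expanders}\label{s:ex}

To check \eqref{M3} we use \cite[Theorem 3.1]{HLYZ}. It states that, for an absolute constant $C_0$ and every irreducible symmetric chain,
\begin{equation}\label{e:apriori}
P_t(x)\le\frac{C_0}t\sup_y\int_0^tp_s(y,y)\dd s .
\end{equation}
Recall also that $p_s(x,x)$ is nonincreasing in $s$ for symmetric chains.

\begin{lemma}\label{l:trans}
A sequence of transitive chains and times is in the mean field regime with $\rho=G(t)/t$ provided that
\begin{equation}\label{e:slow}
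t\,p_{ut}(o,o)=o(G(t))\qquad\text{for every fixed }u>0 .
\end{equation}
\end{lemma}

\begin{proof}
Condition \eqref{e:slow} is \eqref{M2}. By monotonicity it implies $G(ut)\sim G(t)$ for every fixed $u>0$. Then \eqref{e:apriori} gives \eqref{M3}.

Put $w(a)=\sum_y\P_{x,y}(\RM\le a)$. The expected time that walks from $x$ and $y$ spend together during $[0,a]$, summed over $y$, is $a$. For two walks starting at the same site, this expected time is $G(2a)/2$. The strong Markov property at $\RM$ therefore gives
\[
a\le w(a)\,G(2a)/2,\qquad w(a)\,G(2b)/2\le a+b
\]
for all $a,b>0$. Take $a=ut$ and $b=\delta t$. Letting $n\to\infty$ and then $\delta\to0$ proves \eqref{M1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}]
(a) If the graph is transient, then $p_s(o,o)$ is monotone and integrable. So $sp_s(o,o)\to0$ and \eqref{e:slow} holds. If it is recurrent, then $G(t)\to\infty$. On a transitive graph of at least quadratic growth, Varopoulos's bound gives $p_s(o,o)\le C/s$ (see \cite[Sections 5 and 14]{Woess}). So \eqref{e:slow} holds again.

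(b) Let $\lambda_2,\lambda_3,\dots$ be the nonzero eigenvalues of minus the generator. Then $|V|p_s(o,o)=1+\sum_ie^{-\lambda_is}$. The eigentime identity gives $\sum_i1/\lambda_i=2\M$ (see \cite[Section 2.2]{HLYZ}). Since $\lambda_it\to\infty$ uniformly in $i$ and $t\ll\M$, we have $|V|G(t)\sim2\M$ and
\[
|V|\,t\,p_{ut}(o,o)=t+\sum_i\lambda_i^{-1}(\lambda_it)e^{-u\lambda_it}=o(\M).
\]
Now apply Lemma \ref{l:trans}.

(c) By the proof of (b) and passage to subsequences, we may assume $t=O(\rel)$. Then $a=\min(ut,\rel)$ has order $t$, and $a\to\infty$. Uniform transience gives
\[
\frac a2\,p_{ut}(o,o)\le\int_{a/2}^{\rel}p_s(o,o)\dd s\to0 .
\]
Since $G(t)\ge1-e^{-t}$, \eqref{e:slow} follows.

(d) Let $\bar d$ bound the degrees. A stationary walk and an independent walk from $x$ jump onto one another at expected rate at most $2\bar d/|V|$. Hence
\begin{equation}\label{e:short}
|V|\,\P_{x,\pi}(\RM\le a)\le1+2\bar da .
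\end{equation}
In particular $\M\ge c|V|$. On the other hand, $\M$ is at most the maximal expected hitting time \cite[Proposition 14.5]{AF}, which is at most $2|V|\rel$. So $\M\asymp|V|$ and $\rho\asymp1/t$. The bound $|p_s(x,y)-1/|V||\le e^{-s/\rel}$ gives \eqref{M2}, and with \eqref{e:apriori} it gives \eqref{M3}.

The sum in \eqref{M1} equals $|V|\P_{x,\pi}(\RM\le ut)$. Put $a=2\rel\log|V|=o(t)$. By \eqref{e:short}, meetings before time $a$ contribute $o(t)$. At time $a$, the pair of walks has density $1+O(1/|V|)$ with respect to $\pi\otimes\pi$. The Aldous--Brown inequality \cite[Theorem 1]{AB}, applied to the product chain, states that
\[
\big|\P_{\pi,\pi}(\RM>b)-e^{-b/\M}\big|\le\rel/\M .
\]
Taking $b=ut-a$ shows that the sum is $(1+o(1))|V|ut/\M$, uniformly in $x$. This is \eqref{M1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:zd}]
Apply Theorems \ref{t:field} and \ref{t:ex}(a) with $\ell$ a large constant times $t^{d/2}$. Then $\rho\ell\asymp G(t)t^{d/2-1}\to\infty$, also when $d=2$. Let $H_a=e^{a\Delta/(2d)}$. By the central limit theorem for a single walk, the limit of $\Xi^t$ is the centered Gaussian field whose covariance, for $u\le v$ and test functions $\varphi,\chi$, is
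\[
\frac u{v^2}\langle\varphi,H_{v-u}\chi\rangle-\frac2{u^2v^2}\int_0^us^2\langle\varphi,H_{u+v-2s}\chi\rangle\dd s .
\]
Here the inner products are in $L^2(\mathbb R^d)$. The propagator of \eqref{e:spde} from time $s$ to time $u$ is $(s/u)^2H_{u-s}$. Its mild solution therefore has covariance
\[
\frac1{u^2v^2}\int_0^u\Big(s^2\langle H_{u-s}\varphi,H_{v-s}\chi\rangle+\frac{s^3}d\langle\nabla H_{u-s}\varphi,\nabla H_{v-s}\chi\rangle\Big)\dd s .
\]
The second term of the integrand is $s^3\partial_s\langle H_{u-s}\varphi,H_{v-s}\chi\rangle$. Integration by parts shows that the two covariances agree.
\end{proof}

\end{document}
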